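\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\vc}{\mathbf c}
\newcommand{\ve}{\mathbf e}
\newcommand{\vg}{\mathbf g}
\newcommand{\vm}{\mathbf m}
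\newcommand{\vt}{\mathbf t}
\newcommand{\vu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\vw}{\mathbf w}
\newcommand{\vx}{\mathbf x}
\newcommand{\vy}{\mathbf y}
\newcommand{\vz}{\mathbf z}
\newcommand{\bgam}{\boldsymbol\gamma}
\newcommand{\blam}{\boldsymbol\lambda}
\newcommand{\bkap}{\boldsymbol\kappa}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\hp}{h_{\mathbb P}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\mand}{\qquad\text{and}\qquad}

\begin{document}

\title[Polynomial bounds with finitely many exceptions]
{Polynomial bounds, with finitely many exceptions, for equations in multiplicative groups and for zeros of linear recurrence sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $d$ there is a finite set of algebraic numbers with the following property. A simple non-degenerate linear recurrence sequence of order $d$ in characteristic zero has at most $d^4/3$ zeros, unless a nonzero power of a ratio of two of its characteristic roots lies in this set. For sequences of rational numbers only finitely many ratios are excluded. The best published uniform bound is exponential in a power of $d$.

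We also show that the non-degenerate solutions of a system with $d$ monomials, in a torsion-free multiplicative group of rank $r$, lie in at most $\binom d2^{r(r+1)}$ translates of a finite set. This set does not depend on the field, the group or the coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Set-up}
Throughout, $K$ is an algebraically closed field containing the field $\Qb$ of algebraic numbers.

Uniform counting results for equations in multiplicative groups, such as those of Bhakta, Ostafe and Shparlinski~\cite{BOS}, rest on the unit equation
\begin{equation}\label{eq:unit}
a_1w_1+\ldots+a_nw_n=1,\qquad (w_1,\ldots,w_n)\in\Gamma,
\end{equation}
where $a_1,\ldots,a_n\in K^*$ and $\Gamma\subseteq (K^*)^n$ is a group of rank $r$. Evertse, Schlickewei and Schmidt~\cite{ESS} bounded the number of solutions without vanishing subsums in terms of $n$ and $r$. Amoroso and Viada~\cite[Theorem~6.2]{AV09} improved their bound to
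\begin{equation}\label{eq:AV}
(8n)^{4n^4(n+r+1)}.
\end{equation}
Our concern is the dependence on the number of terms.

The classical case is that of a cyclic group. A \emph{simple} linear recurrence sequence of order $d$ has the form
\begin{equation}\label{eq:lrs}
u(x)=\beta_1\alpha_1^x+\ldots+\beta_d\alpha_d^x,\qquad x\in\Z,
\end{equation}
with $\alpha_i,\beta_i\in K^*$ and distinct \emph{characteristic roots} $\alpha_i$. We call it \emph{non-degenerate} if no ratio $\alpha_i/\alpha_j$, $i\ne j$, is a root of unity. By~\eqref{eq:AV}, applied to the minimal vanishing subsums of~\eqref{eq:lrs}, such a sequence has at most $\exp(O(d^5\log d))$ zeros. For sequences which are not simple, see~\cite{Sch,AV11}. The best known examples, due to Bavencoffe and B\'ezivin~\cite{BaBe}, have only quadratically many zeros, and the truth is expected to be polynomial in $d$; see, for instance,~\cite{FrSh}.

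Over function fields, Evertse and Zannier~\cite{EvZa} obtained bounds for~\eqref{eq:unit} which are polynomial in $n$ for fixed $r$. Their proof differentiates the equation, so it does not apply to algebraic numbers.

Here we show that polynomial bounds hold over every field of characteristic zero, for algebraic numbers of any degree and height, once we disregard solutions whose quotients lie in a certain finite set. This set depends only on the shape of the equation and on $r$. We do not estimate its size, so the polynomial bound without exceptions remains open.

\subsection{Equations in groups of finite rank}
Let $\cM\subseteq\Z^n$ be a set of $d\ge2$ vectors. We consider systems
\begin{equation}\label{eq:syst}
\sum_{\vm\in\cM}a_{j,\vm}\vw^{\vm}=0,\qquad j=1,\ldots,k,
\end{equation}
with arbitrary coefficients $a_{j,\vm}\in K$, where $\vw^\vm=w_1^{m_1}\cdots w_n^{m_n}$. The diagonal systems of~\cite{BOS} have this form.

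We call a solution $\vw\in(K^*)^n$ \emph{degenerate} if $\cM$ has a partition into blocks such that
\begin{itemize}
\item in every equation, the subsum over every block vanishes at $\vw$;
\item the differences $\vm-\vm'$, with $\vm,\vm'$ in the same block, do not span $\Q^n$.
\end{itemize}
Equivalently, $\vw$ lies on a translate of a subtorus of positive dimension which consists of solutions. For~\eqref{eq:unit} this means that some subsum vanishes.

\begin{thm}\label{thm:group}
For any $\cM$ and any $r\ge1$ there is a finite set $\cE\subseteq(\Qb^*)^n$, depending only on $\cM$ and $r$, with the following property. For any system~\eqref{eq:syst} and any torsion-free group $\Gamma\subseteq(K^*)^n$ of rank at most $r$, the non-degenerate solutions in $\Gamma$ are covered by at most
\[
\binom d2^{r(r+1)}
\]
sets of the form $\vw\cE$ with $\vw\in\Gamma$.
\end{thm}

In particular, we have the following complement to~\eqref{eq:AV}.

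\begin{cor}\label{cor:unit}
For any $n$ and $r$ there is a finite set $\cE_{n,r}$ of points of $(\Qb^*)^n$, not containing $(1,\ldots,1)$, such that~\eqref{eq:unit} has at most $\binom{n+1}{2}^{r(r+1)}$ non-degenerate solutions whenever $\Gamma$ is torsion-free, has rank at most $r$, and is disjoint from $\cE_{n,r}$.
\end{cor}

For example, this applies to every group of rank $r$ whose coordinates are positive rationals composed of primes larger than some $p_0(n,r)$.

Results with finitely many exceptions go back to Evertse, Gy\H ory, Stewart and Tijdeman~\cite{EGST}. There the group is fixed and the exceptional coefficients depend on it. Here one finite set serves all groups and all coefficients.

In Section~\ref{sec:low} we show that the exponent must grow at least linearly in $r$, and that torsion cannot be allowed.

\subsection{Zeros of linear recurrence sequences}
For sequences we count all zeros, including those with vanishing subsums.

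\begin{thm}\label{thm:lrs}
For any $d\ge2$ there is a finite set $\cF_d\subseteq\Qb^*$ with the following property. Let $\cZ$ be a set of zeros of a simple non-degenerate sequence~\eqref{eq:lrs} such that
\begin{equation}\label{eq:avoid}
(\alpha_i/\alpha_j)^{x-y}\notin\cF_d
\end{equation}
for all $i\ne j$ and all distinct $x,y\in\cZ$. Then
\[
\sharp\,\cZ\le d^4/3.
\]
\end{thm}

No choice of $\cF_d$ allows a bound below $\binom d2$, see Section~\ref{sec:low}.

\begin{cor}\label{cor:lrs}
Let $u$ be a simple non-degenerate sequence of order $d$.
\begin{itemize}
\item[(i)] There is a constant $h_d$, depending only on $d$, such that $u$ has at most $d^4/3$ zeros if each ratio $\alpha_i/\alpha_j$, $i\ne j$, is transcendental or has height greater than $h_d$.
\end{itemize}
Suppose also that the characteristic polynomial of $u$ is defined over a number field of degree at most $e$.
\begin{itemize}
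\item[(ii)] There is a finite set, depending only on $d$ and $e$, such that $u$ has at most $d^4/3$ zeros if no ratio $\alpha_i/\alpha_j$, $i\ne j$, belongs to it.
\item[(iii)] In all cases, the zeros of $u$ lie in at most $d^4/3$ intervals of length bounded in terms of $d$ and $e$.
\end{itemize}
\end{cor}

Indeed, let $h_d$ be an upper bound for the heights of the elements of $\cF_d$. Then~\eqref{eq:avoid} can fail only if $\alpha_i/\alpha_j$ is algebraic and
\[
|x-y|\,h(\alpha_i/\alpha_j)\le h_d.
\]
This gives~(i). In~(ii) and~(iii) the ratios have degree at most $ed^2$. By Northcott's theorem only finitely many such numbers have height at most $h_d$, which gives~(ii). Their nonzero heights are bounded away from zero, so~(iii) follows by taking a maximal set $\cZ$ satisfying~\eqref{eq:avoid}.

Over $\Q$, non-degeneracy itself only excludes finitely many values of the ratios. Thus~(ii) says that a finite enlargement of this list turns the Skolem--Mahler--Lech theorem into a polynomial bound.

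\subsection{Our approach and its origins}
Infinitely many essentially different counterexamples would sweep out an algebraic family of solutions, in which we can differentiate. However, the generic member of this family generates a group of uncontrolled rank, so function field bounds do not apply directly. Our main step is Lemma~\ref{lem:key}. It finds non-constant subfamilies on which the rank, modulo constants, is at most $r(r+1)$. These ranks add up along a chain of subfamilies, so repeating the argument costs nothing.

On each subfamily we use the Wronskian method of~\cite{EvZa}, which builds on work of Bombieri, Mueller and Zannier~\cite{BMuZ}. The idea of treating many solutions as one unlikely intersection appears in work of Zilber~\cite{Zil} and Stoll~\cite{Sto}. We need only a weak form of the Zilber--Pink conjecture, which we derive from published results in Appendix~\ref{app:ZP}.

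\subsection{Notation}
We write $\sharp\,\cA$ for the cardinality of a set $\cA$, $h$ for the absolute logarithmic Weil height, and $\G$ for the multiplicative group viewed as an algebraic group. Points of $\G^n$ are multiplied coordinatewise. We put
\[
D=\binom d2.
\]

\section{Preliminaries}

\subsection{Ultralimits}
We fix a non-principal ultrafilter on the positive integers. A property holds for \emph{almost all} $\nu$ if it holds on a member of the ultrafilter. Let $L$ be the corresponding ultrapower of $\C$, which is an algebraically closed field containing $\C$. The \emph{ultralimit} of a complex sequence $(a_\nu)$ is its class in $L$.

A polynomial relation holds between ultralimits if and only if it holds between the terms for almost all $\nu$. In particular, a sequence which eventually avoids each algebraic number has a transcendental ultralimit.

\subsection{Intersections with algebraic subgroups}
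The following statement is our only arithmetic input.

\begin{prop}\label{prop:ZP}
Let $Y\subseteq\G^m$ be an irreducible subvariety over $\Qb$, not contained in a proper algebraic subgroup, and let $\rho\ge1$. If the points of $Y$ lying in algebraic subgroups of dimension at most $\rho$ are Zariski dense in $Y$, then
\[
m-\dim Y\le2\rho-1.
\]
\end{prop}

Algebraic subgroups are defined over $\Q$, so it does not matter whether we use algebraic or complex points here.

The Zilber--Pink conjecture gives $\rho$ in place of $2\rho-1$. Proofs of it were announced in 2026, see~\cite{OAI1} for abelian varieties and~\cite{OAI2,ZPs} for wider settings. We therefore claim no novelty for Proposition~\ref{prop:ZP}. We prove it in Appendix~\ref{app:ZP} so that our results do not depend on these preprints.

\subsection{Linear relations between exponentials}
For $i=1,\ldots,d$, let $f_i$ be a holomorphic function and $\vg_i$ a vector of $q$ holomorphic functions on a disc. Put
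\[
E_i(\vt,z)=\exp\left(f_i(z)+\langle\vt,\vg_i(z)\rangle\right),\qquad \vt\in\C^q,
\]
where $\langle\cdot,\cdot\rangle$ is the standard bilinear form. An irreducible subvariety $W\subseteq\C^q$ partitions the indices into \emph{$W$-blocks}: we put $i$ and $j$ in the same block if $\langle\vt-\vt',\vg_i-\vg_j\rangle$ is a constant function for all $\vt,\vt'\in W$.

The next lemma is a variant of the main argument of~\cite{EvZa}.

\begin{lem}\label{lem:wronsk}
For any such $W$ there is a polynomial $P_W$ of degree at most $D$, not identically zero on $W$, with the following property. If $\vt\in W$, $P_W(\vt)\ne0$, and
\[
c_1E_1(\vt,\cdot)+\ldots+c_dE_d(\vt,\cdot)=0,\qquad c_1,\ldots,c_d\in\C,
\]
then the subsum over each $W$-block vanishes.
\end{lem}

\begin{proof}
Let $e$ be the largest dimension, over $\vt\in W$, of the span of the functions $E_i(\vt,\cdot)$. Choose a set $\cI$ of $e$ indices and a point $z_0$ such that, for some $\vt\in W$, the Wronskian of $E_i(\vt,\cdot)$, $i\in\cI$, is nonzero at $z_0$. Subtracting constants from $f_i$ and $\vg_i$ only rescales the functions $E_i(\vt,\cdot)$, so we may assume that $f_i(z_0)=0$ and $\vg_i(z_0)=0$.

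The $l$th derivative of $E_i(\vt,\cdot)$ at $z_0$ is then a polynomial $p_{l,i}(\vt)$ of degree at most $l$. Put
\[
P_W=\det\left(p_{l,i}\right)_{0\le l<e,\ i\in\cI}.
\]
It has degree at most $\binom e2\le D$, and $W^\circ=\{\vt\in W:~P_W(\vt)\neq0\}$ is not empty. For $\vt\in W^\circ$ the space of relations has dimension $d-e$, so it equals the kernel of the $e\times d$ matrix $(p_{l,i}(\vt))$. By Cramer's rule it has a basis whose entries are regular functions on $W^\circ$. Each basis vector satisfies
\begin{equation}\label{eq:relfam}
\sum_{i=1}^d c_i(\vt)\exp\left(f_i(z)+\langle\vt,\vg_i(z)\rangle\right)=0,\qquad \vt\in W^\circ.
\end{equation}
For $z$ outside a countable set, $\langle\vt,\vg_i(z)-\vg_j(z)\rangle$ is constant on $W$ exactly when $i$ and $j$ lie in the same $W$-block.

Now, exponentials of rational functions $\ell_1,\ell_2,\ldots$ on $W$ with non-constant differences are linearly independent over $\C(W)$. Indeed, differentiating a shortest relation $\sum_a\kappa_a\exp(\ell_a)=0$ gives
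\[
\mathrm d\log(\kappa_1/\kappa_2)=\mathrm d(\ell_2-\ell_1).
\]
On a smooth projective model of $W$ the left-hand side has at most simple poles, while the right-hand side has a multiple pole.

Hence each block subsum in~\eqref{eq:relfam} vanishes for these $z$, and so for all $z$.
\end{proof}

\begin{lem}\label{lem:bezout}
Let $W\subseteq\C^q$ be an irreducible variety and let $\cT\subseteq W$. Suppose that for each irreducible $W'\subseteq W$ of positive dimension, some polynomial of degree at most $D$ vanishes on $\cT\cap W'$ but not on $W'$. Then $\sharp\,\cT\le D^{\dim W}\deg W$.
\end{lem}

\begin{proof}
This is clear if $W$ is a point. Otherwise, by B\'ezout's theorem, $\cT$ lies on irreducible subvarieties of dimension $\dim W-1$ and of total degree at most $D\deg W$, and we use induction.
\end{proof}

\subsection{Solutions modulo a subfield}
In the next two lemmas, $F$ is a countable algebraically closed subfield of $L$.

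\begin{lem}\label{lem:arc}
For any finite set $\cA\subseteq L^*$ there is a homomorphism $\iota$ from $F[a^{\pm1}:~a\in\cA]$ to the ring of holomorphic functions on a disc centred at $0$, such that $\iota(F)\subseteq\C$ and $\iota(a)$ is non-constant for all $a\in\cA\setminus F$.
\end{lem}

\begin{proof}
Embed $F$ in $\C$. After extension of scalars, our ring is the coordinate ring of an irreducible complex variety, on which all $a\in\cA\setminus F$ are non-constant. Choose a smooth point at which their differentials are nonzero. Then restrict to a holomorphic arc through this point whose tangent vector is annihilated by none of these differentials.
\end{proof}

The functions $\iota(a)$, $a\in\cA$, have no zeros, so they have holomorphic logarithms.

\begin{lem}\label{lem:ff}
Let $\vw_1,\ldots,\vw_N\in(L^*)^n$ be non-degenerate solutions of a system~\eqref{eq:syst} with coefficients in $L$. Suppose that they are distinct modulo $(F^*)^n$, and that their quotients generate a subgroup of rank $q$ in $(L^*/F^*)^n$. Then $N\le D^q$.
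\end{lem}

\begin{proof}
Let $\sum_\vm b_\vm\vw^\vm$ be a sufficiently general integer linear combination of the equations. Then a subsum of it vanishes at some $\vw_j$ only if the same subsum of every equation does. Monomials with $b_\vm=0$ occur in no equation, and we discard them.

Since $L^*/F^*$ is torsion-free, there are $\bgam_1,\ldots,\bgam_q\in(L^*)^n$ with
\begin{equation}\label{eq:param}
\vw_j=\vc_j\vw_1\bgam_1^{t_{j,1}}\cdots\bgam_q^{t_{j,q}},\qquad \vc_j\in(F^*)^n,\quad \vt_j\in\Z^q.
\end{equation}
Apply Lemma~\ref{lem:arc} to the set consisting of the $b_\vm$, the coordinates of all $\bgam_l$, $\vw_j$ and $\vw_j/\vw_{j'}$, and the nonzero subsums of all $\sum_\vm b_\vm\vw_j^\vm$. Put
\[
G(\vt)=\sum_{l=1}^q t_l\left(\log\iota(\bgam_l)-\log\iota(\bgam_l)(0)\right),
\]
which is a vector of $n$ holomorphic functions. The vectors $G(\vt_j)$ are distinct, because $\iota(\vw_j/\vw_{j'})$ is non-constant for $j\ne j'$. Replacing $\C^q$ by its quotient by $\ker G$, we may therefore assume that $G$ is injective and the $\vt_j$ are still distinct.

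We apply Lemma~\ref{lem:wronsk} to the functions
\[
E_\vm(\vt,\cdot)=\iota(b_\vm\vw_1^\vm)\exp\langle\vm,G(\vt)\rangle,
\]
noting that $\iota(b_\vm\vw_j^\vm)$ is a nonzero constant multiple of $E_\vm(\vt_j,\cdot)$. Suppose that $\vt_j\in W$ and $P_W(\vt_j)\ne0$. Then the subsum of $\sum_\vm b_\vm\vw_j^\vm$ over each $W$-block is annihilated by $\iota$, and so it is zero. As $\vw_j$ is non-degenerate, the differences within $W$-blocks span $\Q^n$. Hence $G(\vt-\vt')=0$ for all $\vt,\vt'\in W$, that is, $W$ is a point.

Thus Lemma~\ref{lem:bezout} applies to $\cT=\{\vt_1,\ldots,\vt_N\}$ and gives the result.
\end{proof}

\subsection{Limits of groups of bounded rank}\label{sec:key}
For each $\nu$, let $\vw_{1,\nu},\ldots,\vw_{N,\nu}$ be elements of a torsion-free group $\Gamma_\nu\subseteq(\C^*)^n$ of rank at most $r$. Let $\vw_1,\ldots,\vw_N\in(L^*)^n$ be their ultralimits, and let $\Lambda$ be the group which these generate. For $\cJ\subseteq\{1,\ldots,N\}$, let $\Lambda_\cJ$ be the group generated by $\vw_j/\vw_{j'}$, $j,j'\in\cJ$.

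For a subgroup $\Delta\subseteq\Lambda$ we denote by $V(\Delta)\subseteq L^*$ the group generated by the coordinates of its elements. We denote by $F(\Delta)$ the algebraic closure of $\Q(V(\Delta))$ in $L$.

\begin{lem}\label{lem:key}
There is a homomorphism $\psi:\Lambda\to\Z^{r(r+1)}$ such that for every $\cJ$:
\begin{itemize}
\item[(a)] if $F(\Lambda_\cJ)\ne\Qb$, then $F(\Lambda_\cJ\cap\ker\psi)\ne F(\Lambda_\cJ)$;
\item[(b)] if $\rank\psi(\Lambda_\cJ)\le r$, then $\psi$ is injective on $\Lambda_\cJ$.
\end{itemize}
\end{lem}

\begin{proof}
The group $V(\Lambda)$ is finitely presented. So for almost all $\nu$, sending the coordinates of each $\vw_j$ to those of $\vw_{j,\nu}$ defines a homomorphism $\sigma_\nu:V(\Lambda)\to\C^*$. Acting coordinatewise, it maps $\Lambda$ into $\Gamma_\nu$. Each $v\in V(\Lambda)$ is the ultralimit of $\sigma_\nu(v)$.

For any subgroup $\Delta\subseteq\Lambda$ there are integers $r(\Delta)\le r$ and $\rho(\Delta)$ such that
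\[
\rank\sigma_\nu(\Delta)=r(\Delta)\mand\rank\sigma_\nu(V(\Delta))=\rho(\Delta)
\]
for almost all $\nu$. We call such $\nu$ \emph{typical} for $\Delta$. If $\Delta$ is non-trivial, then $r(\Delta)$ and $\rho(\Delta)$ are positive, since $\Gamma_\nu$ is torsion-free.

Put $\tau(\Delta)=\trdeg_\Q F(\Delta)$. We claim that for non-trivial $\Delta$,
\begin{equation}\label{eq:predim}
\tau(\Delta)\le\rank V(\Delta)\le\tau(\Delta)+2\rho(\Delta)-1.
\end{equation}
Let $\vz$ be a maximal multiplicatively independent tuple in $V(\Delta)$, and let $Y$ be its Zariski closure over $\Qb$. Then $\dim Y=\tau(\Delta)$, which gives the first inequality, and $Y$ lies in no proper algebraic subgroup. For almost all $\nu$, the point $\sigma_\nu(\vz)$ lies on $Y$, belongs to an algebraic subgroup of dimension $\rho(\Delta)$, and avoids any given proper subvariety of $Y$ defined over $\Qb$. So the second inequality follows from Proposition~\ref{prop:ZP}.

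We now choose $\nu_0,\ldots,\nu_r$ one after another, so that $\nu_i$ is typical for each of the finitely many groups
\[
\Lambda_\cJ\cap\ker\sigma_{\nu_0}\cap\ldots\cap\ker\sigma_{\nu_{i-1}}.
\]
Let $\psi=(\sigma_{\nu_0},\ldots,\sigma_{\nu_r})$. Its image is a free abelian group of rank at most $r(r+1)$, which we embed in $\Z^{r(r+1)}$.

Fix $\cJ$ and denote the above groups by $\Delta_i$, $i=0,\ldots,r+1$. Thus $\Delta_0=\Lambda_\cJ$ and $\Delta_{r+1}=\Lambda_\cJ\cap\ker\psi$. If $\Delta_{r+1}$ is trivial, then (a) and~(b) hold. Suppose that it is not. Then
\begin{equation}\label{eq:chain}
r\ge r(\Delta_0)\ge\ldots\ge r(\Delta_r)\ge1.
\end{equation}
Since $\Delta_i/\Delta_{i+1}$ has rank $r(\Delta_i)$, we have $\rank\psi(\Lambda_\cJ)\ge r+1$. This proves~(b).

By~\eqref{eq:chain}, we have $r(\Delta_l)=r(\Delta_{l+1})$ for some $l\le r-1$. So $\sigma_\nu(\Delta_{l+1})$ has finite index in $\sigma_\nu(\Delta_l)$ for almost all $\nu$, and hence $\rho(\Delta_l)=\rho(\Delta_{l+1})$. For each $i\le r$, the map $\sigma_{\nu_i}$ is trivial on $V(\Delta_{i+1})$ and has rank $\rho(\Delta_i)$ on $V(\Delta_i)$. Using this for $i=l$ and $i=l+1$, we obtain
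\[
\rank V(\Delta_l)\ge\rank V(\Delta_{l+2})+2\rho(\Delta_l)\ge\tau(\Delta_{l+2})+2\rho(\Delta_l).
\]
Together with~\eqref{eq:predim} this gives $\tau(\Delta_{l+2})<\tau(\Delta_l)$, which proves~(a).
\end{proof}

\section{Proof of Theorem~\ref{thm:group}}

\subsection{Passing to the limit}\label{sec:limit}
Suppose that the result fails for some $\cM$ and $r$, and put
\[
N=D^{r(r+1)}+1.
\]
Let $\cE_1\subseteq\cE_2\subseteq\ldots$ be finite sets with union $(\Qb^*)^n$, which contain the identity and are closed under inversion. For each $\nu$ there are a system, a group $\Gamma_\nu$ as in the theorem, and non-degenerate solutions $\vw_{1,\nu},\ldots,\vw_{N,\nu}\in\Gamma_\nu$, no two of which have their quotient in $\cE_\nu$.

We may assume that these solutions generate $\Gamma_\nu$. Only the linear span of the equations matters, so we may also take $k=d$. The field generated over $\Qb$ by the coefficients and the coordinates embeds in $\C$ over $\Qb$, so we may take $K=\C$.

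Non-degeneracy is determined by the vanishing or non-vanishing of finitely many subsums. Hence the ultralimits $\vw_1,\ldots,\vw_N$ are non-degenerate solutions of a system~\eqref{eq:syst} over $L$, and
\begin{equation}\label{eq:transc}
\vw_j/\vw_{j'}\notin(\Qb^*)^n,\qquad j\ne j'.
\end{equation}

\subsection{Induction on the number of solutions}
Let $\psi$ be as in Lemma~\ref{lem:key}. We claim that for every nonempty $\cJ\subseteq\{1,\ldots,N\}$,
\begin{equation}\label{eq:claim}
\sharp\,\cJ\le D^{\rank\psi(\Lambda_\cJ)}.
\end{equation}
For $\cJ=\{1,\ldots,N\}$ this contradicts the choice of $N$.

The claim is trivial if $\sharp\,\cJ=1$. Let $\sharp\,\cJ\ge2$ and put
\[
F=F(\Lambda_\cJ\cap\ker\psi)\mand\Delta=\Lambda_\cJ\cap(F^*)^n.
\]
Since $\Delta$ contains $\Lambda_\cJ\cap\ker\psi$, the rank of $\Lambda_\cJ/\Delta$ is
\[
q=\rank\psi(\Lambda_\cJ)-\rank\psi(\Delta).
\]
We split $\cJ$ into classes according to the value of $\vw_j$ modulo $(F^*)^n$. By Lemma~\ref{lem:ff} there are at most $D^q$ classes. By~\eqref{eq:transc} and Lemma~\ref{lem:key}(a) there are at least two.

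So the inductive assumption applies to each class $\cJ'$. Since $\Lambda_{\cJ'}\subseteq\Delta$, it gives $\sharp\,\cJ'\le D^{\rank\psi(\Delta)}$. Summing over the classes we obtain~\eqref{eq:claim}, which completes the proof.

\section{Proof of Theorem~\ref{thm:lrs}}

\subsection{Passing to the limit}
We use induction on $d$, noting that a sequence of order $1$ has no zeros. Suppose that the result holds for smaller orders but not for $d$, and put $N=\lfloor d^4/3\rfloor+1$.

As in Section~\ref{sec:limit}, we exhaust $\Qb^*$ by increasing finite sets. For the $\nu$th set we choose a complex sequence~\eqref{eq:lrs} with $N$ zeros $x_1,\ldots,x_N$ satisfying~\eqref{eq:avoid} for this set. The points
\[
\vw_{j,\nu}=\left(1,(\alpha_2/\alpha_1)^{x_j},\ldots,(\alpha_d/\alpha_1)^{x_j}\right),\qquad j=1,\ldots,N,
\]
lie in an infinite cyclic group. Write $\vw_j=(w_{j,1},\ldots,w_{j,d})$ for their ultralimits, and $\beta_i\in L^*$ for those of the coefficients. Then
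\begin{equation}\label{eq:limeq}
\beta_1w_{j,1}+\ldots+\beta_dw_{j,d}=0,\qquad j=1,\ldots,N,
\end{equation}
and the numbers
\begin{equation}\label{eq:cross}
\frac{w_{j,i}w_{j',i'}}{w_{j,i'}w_{j',i}},\qquad i\ne i',\quad j\ne j',
\end{equation}
are transcendental. By induction, a given subsum of~\eqref{eq:limeq} with $e$ terms, $1\le e<d$, vanishes for at most $e^4/3$ values of $j$.

Let $\psi:\Lambda\to\Z^2$ be given by Lemma~\ref{lem:key} with $r=1$. By part~(b), applied to pairs, the points $\psi(\vw_j)$ are distinct.

\subsection{The analytic model}\label{sec:model}
Let $\cJ$ have at least two elements, and number the points so that $1\in\cJ$. Put
\[
F=F(\Lambda_\cJ\cap\ker\psi)\mand q=\rank\psi(\Lambda_\cJ)\in\{1,2\}.
\]
Choose $\bgam_1,\ldots,\bgam_q\in\Lambda_\cJ$ mapping to a basis of $\psi(\Lambda_\cJ)$. Then~\eqref{eq:param} holds for $j\in\cJ$, where $\vt_j$ is the vector of coordinates of $\psi(\vw_j/\vw_1)$ in this basis.

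Apply Lemma~\ref{lem:arc} to the $\beta_i$, the coordinates of the $\vw_j$ and $\bgam_l$, and the numbers~\eqref{eq:cross}. Put
\[
E_i(\vt,\cdot)=\iota(\beta_iw_{1,i})\exp\left(\sum_{l=1}^q t_l\log\iota(\gamma_{l,i})\right).
\]
For $j\in\cJ$, the function $\iota(\beta_iw_{j,i})$ is a nonzero constant multiple of $E_i(\vt_j,\cdot)$. We also include the nonzero subsums of~\eqref{eq:limeq} in the set $\cA$ of Lemma~\ref{lem:arc}, so that $\iota$ annihilates none of them. We then have two facts.
\begin{itemize}
\item If $\vt_j\in W$ and $P_W(\vt_j)\ne0$, then the subsum of~\eqref{eq:limeq} over each $W$-block vanishes.
\item If $i$ and $i'$ lie in the same $\C^q$-block, then the numbers~\eqref{eq:cross} belong to $F$ for all $j,j'\in\cJ$.
\end{itemize}

\subsection{Points on a line}\label{sec:line}
Suppose that the points $\psi(\vw_j)$, $j\in\cJ$, are collinear. Then $q=1$, and $F=\Qb$ by Lemma~\ref{lem:key}(b). The numbers~\eqref{eq:cross} are transcendental, so all $\C$-blocks are singletons. No single term of~\eqref{eq:limeq} vanishes, so all $\vt_j$ are roots of $P_\C$. Thus any line contains at most $D$ of the points $\psi(\vw_j)$.

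\subsection{Concluding the proof}
Now take $\cJ=\{1,\ldots,N\}$ in Section~\ref{sec:model}. Since $N>D$, we have $q=2$. By Lemma~\ref{lem:key}(a), some quotient $w_{j,i}/w_{j',i}$ is not in $F$. As $w_{j,1}=w_{j',1}=1$, the indices $1$ and $i$ lie in different $\C^2$-blocks. So some $\C^2$-block has at most $d/2$ elements.

Therefore, by induction, there are at most $d^4/48$ values of $j$ for which the subsums over all $\C^2$-blocks vanish. Let $\cT$ be the set of the remaining points $\vt_j$. It lies on the curve $P_{\C^2}=0$, of degree at most $D$. Let $W$ be an irreducible component of this curve.

If $W$ is a line, then $\sharp\,(\cT\cap W)\le D$ by Section~\ref{sec:line}. Otherwise the differences of points of $W$ span $\C^2$, so the $W$-blocks are the $\C^2$-blocks. Then $P_W$ vanishes on $\cT\cap W$, and $\sharp\,(\cT\cap W)\le D\deg W$ by B\'ezout's theorem.

Summing over $W$, we obtain $\sharp\,\cT\le D^2$. Hence
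\[
N\le\frac{d^4}{4}+\frac{d^4}{48}\le\frac{d^4}{3},
\]
and this contradiction completes the proof.

\section{Concluding remarks}

\subsection{Lower bounds and possible improvements}\label{sec:low}
We first use trinomials, as in~\cite{BaBe}. Let $a,b$ be algebraically independent over $\Q$, let $\alpha_1,\ldots,\alpha_d$ be the roots of $f(T)=T^d-aT-b$, and put
\[
u(x)=\sum_{i=1}^d\frac{\alpha_i^x}{f'(\alpha_i)}.
\]
For $x\ge0$, this is the coefficient of $T^{d-1}$ in the remainder of $T^x$ modulo $f$. Since $T^{i+dj}\equiv T^i(aT+b)^j \pmod f$, the sequence vanishes at the $\binom d2$ integers $i+dj$ with $i,j\ge0$ and $i+j\le d-2$.

If $\lambda$ is a ratio of two distinct roots, then solving for $a$ and $b$ shows that $a^d/b^{d-1}\in\Q(\lambda)$. So $\lambda$ is transcendental, and~\eqref{eq:avoid} holds for any $\cF_d$. Thus the bound of Theorem~\ref{thm:lrs} cannot be reduced below $\binom d2$.

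Next, let $n=er$, and let $\theta_1,\ldots,\theta_e,\lambda_1,\ldots,\lambda_r$ be algebraically independent. By Lagrange interpolation,
\[
\sum_{i=1}^e b_i\theta_i^x=1,\quad 0\le x<e,\qquad\text{where}\quad b_i=\prod_{j\ne i}\frac{1-\theta_j}{\theta_i-\theta_j}.
\]
A nonempty proper subsum has a pole along some hyperplane $\theta_i=\theta_j$, so it is nonzero. Hence the equation
\[
\sum_{l=1}^r\lambda_l\sum_{i=1}^e b_iw_{l,i}=\lambda_1+\ldots+\lambda_r
\]
has $(n/r)^r$ non-degenerate solutions $w_{l,i}=\theta_i^{x_l}$, $0\le x_l<e$, in a torsion-free group of rank $r$. No two of them have an algebraic quotient. So the exponent in Theorem~\ref{thm:group} must grow at least linearly in $r$.

Taking instead $e=2$ and $(\theta_1,\theta_2)=(\zeta,\zeta^{-1})$, where $\zeta$ is a root of unity of large order, we get $2^{n/2}$ non-degenerate solutions in a finite group. Their quotients avoid any prescribed finite set. So Theorem~\ref{thm:group} fails for groups with torsion.

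Finally, the full Zilber--Pink conjecture for tori replaces $2\rho(\Delta)-1$ by $\rho(\Delta)$ in~\eqref{eq:predim}. Then $\psi=(\sigma_{\nu_0},\sigma_{\nu_1})$ already satisfies Lemma~\ref{lem:key}(a), since for non-trivial $\Delta_2$ we have
\[
\rank V(\Delta_0)\ge\tau(\Delta_2)+\rho(\Delta_0)+1.
\]
This improves the bound of Theorem~\ref{thm:group} to $\binom d2^{2r}$, in which the exponent is optimal up to a constant factor.

\subsection{Open questions}
The main question left open is whether~\eqref{eq:avoid} can be dropped. Our compactness argument says nothing about the size of $\cF_d$.

We also ask whether $d^4/3$ can be replaced by $O(d^2)$, and whether Theorem~\ref{thm:lrs} extends to sequences with multiple characteristic roots. In that case the zeros themselves occur in the coefficients of~\eqref{eq:limeq}, and they need not belong to the field $F$ of Section~\ref{sec:model}.

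\appendix
\section{Proof of Proposition~\ref{prop:ZP}}\label{app:ZP}

We sort the coordinates by the growth of their heights, following the treatment of abelian varieties in~\cite{OAI1}. The use of Ax's theorem to pass to a product of quotients is also modelled on~\cite{OAI1}. Large heights are handled by Vojta's method~\cite{Voj}, see also~\cite{Fal,Rem,Hab}. We treat the bounded and the unbounded coordinates separately. This shortens the proof at the cost of the factor $2$.

\subsection{Results from the literature}
We write $|\cdot|$ for the $\ell^1$-norm, and $\hp$ for the projective Weil height of a vector, or of the vector of coefficients of a polynomial. The height of a point of $\G^m$ is the sum of the heights of its coordinates. Sums $\sum_v$ run over the places of a suitable number field and carry the usual weights, so that $h(a)=\sum_v\log\max\{1,|a|_v\}$.

The first result is due to Ax~\cite[Theorem~3]{Ax}.

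\begin{lem}\label{lem:Ax}
Let $\cD$ be a set of derivations of a field of characteristic zero, with common field of constants $C$. Suppose that $\partial y_i=\partial x_i/x_i$ for $i=1,\ldots,m$ and all $\partial\in\cD$. Let $e$ be the dimension of the $\Q$-span of $y_1,\ldots,y_m$ modulo $C$. Then
\[
\trdeg_C C(\vx,\vy)\ge e+\rank\left(\partial y_i\right)_{\partial,i}.
\]
\end{lem}

An irreducible subvariety $W$ of $Y\subseteq\G^m$ is \emph{torsion-anomalous} if it lies in an algebraic subgroup $H$ and
\begin{equation}\label{eq:anom}
\dim W>\max\{0,\ \dim Y+\dim H-m\}.
\end{equation}
The next result is due to Bombieri, Masser and Zannier~\cite[Lemma~8.1]{BMZ}.

\begin{lem}\label{lem:BMZ}
Let $Y\subseteq\G^m$ be an irreducible subvariety over $\Qb$, and let $B\ge0$. Only finitely many algebraic points of $Y$ of height at most $B$ lie in an algebraic subgroup of dimension less than $m-\dim Y$ but on no torsion-anomalous subvariety of $Y$.
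\end{lem}

Let $\delta_1,\ldots,\delta_s$ be positive integers, and let $\vu_1,\ldots,\vu_s$ be blocks of variables. The \emph{weight} of a monomial $\vu_1^{\bkap_1}\cdots\vu_s^{\bkap_s}$ is $\sum_k|\bkap_k|/\delta_k$. The \emph{index} of a function at a point is the least weight of a monomial in its Taylor expansion there.

We use the following form of the product theorem of Faltings~\cite[Section~3]{Fal}; see also the explicit version of Evertse~\cite{Ev}.

\begin{lem}\label{lem:prod}
For any positive integers $n_1,\ldots,n_s$ and any $\varepsilon>0$ there is a constant $c$ with the following property. Suppose that $\delta_k\ge c\delta_{k+1}$ for $k<s$ and that $\delta_s\ge c$. Let $G\ne0$ be a polynomial over $\Qb$, of degree at most $\delta_k$ in the $k$th block of $n_k$ variables. If $G$ has index at least $\varepsilon$ at an algebraic point $(\bxi_1,\ldots,\bxi_s)$, then some $\bxi_k$ is a zero of a polynomial $g\ne0$ with
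\[
\deg g\le c\mand\hp(g)\le c\,\frac{\hp(G)+\delta_1}{\delta_k}.
\]
\end{lem}

Here $g$ is obtained from the Chow form of the proper subvariety through $\bxi_k$ which the product theorem provides. For $s=1$ one adds a dummy variable of degree $1$, evaluated at a number of sufficiently large height.

Finally, we need the absolute Siegel lemma, see~\cite[Lemme~4.7]{DaPh}.

\begin{lem}\label{lem:siegel}
Any system of at most $M/2$ homogeneous linear equations in $M$ unknowns over $\Qb$, each of projective height at most $B$, has a nonzero solution of projective height at most $B+\log M+1$.
\end{lem}

\subsection{Logarithmic forms on products}
In this subsection $Y=Y_1\times\ldots\times Y_s$, where $Y_k\subseteq\G^{m_k}$ is an irreducible complex variety of dimension $n_k$. Put $m=\sum_k m_k\ge1$, and write vectors of length $m$ in blocks, as in $\vx=(\vx_1,\ldots,\vx_s)$ for the coordinates. For $\vv\in\C(Y)^m$ let
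\[
\omega_\vv=\sum_{i=1}^m v_i\,\mathrm d\log x_i.
\]
Let $\cL\subseteq\R^m$ be a linear subspace.

\begin{lem}\label{lem:quot}
If $\dim\cL\ge\dim Y$, then there are subspaces $U_k\subseteq\R^{m_k}$, defined over $\Q$ and not all zero, with the following property. For $U=U_1\oplus\ldots\oplus U_s$, the forms $\omega_\vv$ with $\vv\in\cL\cap U$ span the same $\C(Y)$-space as those with $\vv\in U$.
\end{lem}

\begin{proof}
We identify real subspaces with their spans in $\C(Y)^m$. Let $\cK$ be the kernel of $\vv\mapsto\omega_\vv$, so that $\dim\cK=m-\dim Y$.

Choose a countable algebraically closed field $F_0\subseteq\C$ over which $\cL$ and all $Y_k$ are defined. Choose $\theta_1,\ldots,\theta_s\in\C$ linearly independent over $F_0$, and hence over $F_0(Y)$. The map $\Theta(\vv)=(\theta_1\vv_1,\ldots,\theta_s\vv_s)$ preserves $\cK$, since $Y$ is a product.

Put $\cL'=\Theta^{-1}\cL$, and let $U$ be the span of the rational vectors in $\cK+\cL'$. A rational vector $\vv$ lies in $\cK+\cL'$ if and only if $\Theta(\vv)\in\cK+\cL$. The latter space is defined over $F_0(Y)$, so this holds if and only if it contains each block of $\vv$. Hence $U$ is a direct sum of subspaces $U_k$, and $\Theta U=U$.

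Let $\cD$ consist of the derivations of $\C(Y)/\C$ annihilated by all $\omega_\vv$, $\vv\in\cL'$. It has dimension $m-\dim(\cK+\cL')$. We let it act on the field of meromorphic germs at a smooth point of $Y$, and apply Lemma~\ref{lem:Ax} with $y_i=\log x_i$. For $\vv\in\C^m$, we have $\langle\vv,\vy\rangle\in C$ if and only if $\vv\in\cK+\cL'$. Hence
\[
e=m-\dim U\mand\trdeg_C C(\vy)\le m-\dim(\cL'+U).
\]
Since $\vx^\vv\in C$ for $\vv\in U\cap\Z^m$, we also have $\trdeg_C C(\vx)\le m-\dim(\cK+U)$. Lemma~\ref{lem:Ax} now gives
\[
\dim(\cK+U)+\dim(\cL'+U)\le\dim U+\dim(\cK+\cL'),
\]
that is,
\begin{equation}\label{eq:transv}
(\cK+U)\cap(\cL'+U)=U.
\end{equation}

If $U=0$, then $\cK\cap\cL'=0$. Comparing dimensions, $\cK+\cL'$ is then the whole space, which contradicts $U=0$. So $U\ne0$. Finally, $U\subseteq\cK+\cL'$ and~\eqref{eq:transv} give $U=(\cK\cap U)+(\cL'\cap U)$. Applying $\Theta$ completes the proof.
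\end{proof}

\begin{lem}\label{lem:corner}
Suppose that the forms $\omega_\vv$, $\vv\in\cL$, span the space of rational $1$-forms on $Y$ over $\C(Y)$. Then for each $k$ there are a point $Q_k$ on a smooth birational model of $Y_k$, local coordinates $\bxi_k$ at $Q_k$, and an integer $n_k\times m_k$ matrix $A_k$, such that
\begin{itemize}
\item for all $\ve_k\in\Z^{m_k}$, the function $\vx_k^{\ve_k}\bxi_k^{-A_k\ve_k}$ is a unit at $Q_k$;
\item the map $A=A_1\oplus\ldots\oplus A_s$ sends $\cL$ onto $\R^{\dim Y}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $X$ be a smooth projective variety of dimension $n$ with a simple normal crossings divisor $B$. A \emph{corner} is a point lying on $n$ components of $B$. Let $\omega\ne0$ be a $\C$-linear combination of forms
\[
\eta=\mathrm d\log f_1\wedge\ldots\wedge\mathrm d\log f_n,
\]
where the $f_i$ are units on $X\setminus B$. We claim that $\omega$ has a nonzero iterated residue at some corner.

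This is trivial for $n=0$. The residue along a component of $B$ is a combination of the same kind on that component. So, by induction, it suffices to show that for $n\ge1$ the form $\omega$ is not holomorphic on $X$. Suppose that it is. If $\eta\ne0$, then $(f_1,\ldots,f_n)$ is a generically finite rational map to $\mathbb P^n$. The trace of $\omega$ under this map is a holomorphic $n$-form on $\mathbb P^n$, and so it vanishes. Hence $\int_X\omega\wedge\overline\eta=0$, the integral being absolutely convergent. Thus $\int_X\omega\wedge\overline\omega=0$, a contradiction.

Now choose smooth projective models of the $Y_k$ on which the zeros and poles of the coordinates lie on simple normal crossings divisors. At any corner $Q_k$, the local equations of the components give $\bxi_k$ and $A_k$ with the first property.

Put $n=\dim Y$, and choose $\vv^{(1)},\ldots,\vv^{(n)}\in\cL$ for which the wedge product of the corresponding forms is nonzero. This product lies in the tensor product of the spaces of forms considered above on the $s$ factors. By the claim, its residue at some $(Q_1,\ldots,Q_s)$ is nonzero. This residue equals $\pm\det(A\vv^{(1)},\ldots,A\vv^{(n)})$.
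\end{proof}

\subsection{Separating the heights}
Let $Y$ and $\rho$ be as in Proposition~\ref{prop:ZP}. Choose algebraic points $\vz_\nu\in Y$, lying in algebraic subgroups of dimension at most $\rho$, which eventually avoid each proper subvariety of $Y$ over $\Qb$. Their ultralimit $\vz$ is a generic point of $Y$ with coordinates in the ultrapower $\Omega$ of $\Qb$.

From now on we usually suppress $\nu$. The symbols $O$, $o$, $\gg$ and $\asymp$ refer to almost all $\nu$, with constants independent of $\nu$.

For sequences $H\ge1$, the groups $\{\vv\in\Z^m:~h(\vz^\vv)=O(H)\}$ are saturated in $\Z^m$ and form a finite chain. So, after an automorphism of $\G^m$, we can write $\vz=(\vz_0,\vz_1,\ldots,\vz_s)$ with $\vz_k\in\G^{m_k}$, where $\vz_0$ has bounded height and
\begin{equation}\label{eq:scales}
h(\vz_k^\vv)\asymp H_k,\qquad 1\le k\le s,
\end{equation}
for each fixed nonzero $\vv\in\Z^{m_k}$. Here $1=o(H_1)$ and $H_k=o(H_{k+1})$. We allow $m_0=0$ or $s=0$.

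For $k\ge1$, the elements of $\Omega$ of height $o(H_k)$ form an algebraically closed field $\Omega_k$. Put $\Omega_0=\Qb$, and let $Y_k$ be the Zariski closure of $\vz_k$ over $\Omega_k$. As $\Omega_k$ contains the coordinates of $\vz_0,\ldots,\vz_{k-1}$, we have
\[
\dim Y\ge\dim Y_0+\ldots+\dim Y_s.
\]
It is therefore enough to prove that
\begin{equation}\label{eq:low}
m_0-\dim Y_0\le\rho
\end{equation}
and, if $s\ge1$, that
\begin{equation}\label{eq:high}
\sum_{k=1}^s(m_k-\dim Y_k)\le\rho-1.
\end{equation}

\subsection{Bounded heights: proof of~\eqref{eq:low}}
We drop the subscript $0$. We prove, by induction on $m$, that
\[
m\le\dim Y+\rho
\]
whenever $\vz\in\G^m(\Omega)$ has bounded height and multiplicatively independent coordinates, $Y$ is its closure over $\Qb$, and almost all $\vz_\nu$ lie in algebraic subgroups of dimension at most $\rho$. Here we allow $\rho=0$. If $\dim Y=0$, then $\vz_\nu=\vz$ for almost all $\nu$ and the claim is clear.

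Suppose that $\dim Y>0$ and that the claim fails. By Lemma~\ref{lem:BMZ}, almost every $\vz_\nu$ lies on a torsion-anomalous subvariety $W_\nu\subseteq Y\cap H_\nu$. We may assume that $\dim W_\nu$ and $\dim H_\nu$ do not depend on $\nu$.

The vectors $\vv\in\Z^m$ for which $\vx^\vv$ is constant on almost all $W_\nu$ form a group of rank $m'<m$. A basis of it defines a homomorphism $\pi:\G^m\to\G^{m'}$. Let $Y'$ be the closure of $\pi(Y)$, and let $\rho'=\dim\pi(H_\nu)$ for almost all $\nu$. By induction, applied to $\pi(\vz)$,
\begin{equation}\label{eq:ind}
\dim Y'+\rho'\ge m'.
\end{equation}

Now take the field of meromorphic germs at a smooth point of $W_\nu(\C)$, with its $\dim W_\nu$ partial derivatives, and form the ultraproduct of these fields. Its field of constants is $L$. We apply Lemma~\ref{lem:Ax} to the coordinates $\vx$ and their logarithms $\vy$.

The point $\vx$ lies in the fibre of $Y$ above the generic point $\pi(\vz)$ of $Y'$. This fibre has dimension $\dim Y-\dim Y'$. Since $W_\nu$ lies in a coset of $H_\nu\cap\ker\pi$, the point $\vy$ lies in an affine subspace over $L$ of dimension $\dim H_\nu-\rho'$. Hence
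\[
(\dim Y-\dim Y')+(\dim H_\nu-\rho')\ge(m-m')+\dim W_\nu.
\]
Adding~\eqref{eq:ind}, we obtain a contradiction with~\eqref{eq:anom}.

\subsection{Unbounded heights: proof of~\eqref{eq:high}}
We discard $\vz_0$. Thus we now write $\vz=(\vz_1,\ldots,\vz_s)$, $m=m_1+\ldots+m_s$ and $Y=Y_1\times\ldots\times Y_s$. Suppose that~\eqref{eq:high} fails, that is, $m-\rho\ge\dim Y$.

\subsubsection*{The limit of the multiplicative relations}
For each $\nu$ define a seminorm on $\R^m$ by
\[
\|\blam\|=\sum_v\left|\sum_{i=1}^m\lambda_i\log|z_i|_v\right|.
\]
Then $\|\blam\|=O(\sum_k|\blam_k|H_k)$, and the kernel has dimension at least $m-\rho$. Apply the map $\blam\mapsto(H_1\blam_1,\ldots,H_s\blam_s)$ to this kernel, and let $\cL$ be the limit of the images in the real Grassmannian, along the ultrafilter. Then $\dim\cL\ge\dim Y$ and
\begin{equation}\label{eq:small}
\|(\blam_1/H_1,\ldots,\blam_s/H_s)\|=o(1),\qquad\blam\in\cL.
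\end{equation}

The field $\Omega$ is isomorphic to $\C$, so Lemma~\ref{lem:quot} applies. We replace $\vz_k$ by its image under a basis of the characters in $U_k\cap\Z^{m_k}$, omit the blocks with $U_k=0$, and replace $\cL$ by $\cL\cap U$. This preserves~\eqref{eq:scales} and~\eqref{eq:small}, and the assumption of Lemma~\ref{lem:corner} now holds. By~\eqref{eq:scales}, we have $n_k=\dim Y_k\ge1$.

The varieties $Y_k$ and the data of Lemma~\ref{lem:corner} are described by finitely many polynomials. So they are ultralimits of data of the same kind over $\Qb$, of bounded degree and with the same matrix $A$. Below we work with these, for almost all $\nu$. Expanding at $(Q_1,\ldots,Q_s)$, we see that
\begin{equation}\label{eq:indep}
\text{monomials $\vx^\ve$ with distinct $A\ve$ are linearly independent on $Y$.}
\end{equation}

Put
\[
T=H_s^2,\qquad\delta_k=\lceil T/H_k\rceil,\qquad\Pi=\delta_1^{n_1}\cdots\delta_s^{n_s}.
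\]
Then $1=o(\delta_s)$, $\delta_{k+1}=o(\delta_k)$, $\delta_1=o(T)$ and $\log\Pi=o(T)$.

\subsubsection*{Many monomials of small height}
Fix a sufficiently small $c>0$. Let $\vy\in A\Z^m$ satisfy $|\vy_k|\le c\delta_k$ for all $k$. Since $A$ is surjective on $\cL$, there is $\blam\in\cL$ with $|\blam|\le1/2$ and $A_k\blam_k=\vy_k/\delta_k$ for all $k$. Since $\ker A\cap\Z^m$ is cocompact in $\ker A$, there is $\ve\in\Z^m$ with
\[
A\ve=\vy\mand|\ve_k-\delta_k\blam_k|=O(1),\quad k=1,\ldots,s.
\]
Choosing one such $\ve$ for each $\vy$, we get a set $\cP$ with $\sharp\,\cP\asymp\Pi$ whose elements satisfy $|\ve_k|\le\delta_k$.

Express each $\blam$ in a fixed basis $\blam^{(1)},\blam^{(2)},\ldots$ of $\cL$. The coefficients are bounded. Estimating $\max_{\ve\in\cP}\log|\vz^\ve|_v$ at each place and using~\eqref{eq:small}, we obtain
\begin{equation}\label{eq:monom}
\hp\left((\vz^\ve)_{\ve\in\cP}\right)=O\left(\sum_l\left\|\left(\delta_k\blam^{(l)}_k\right)_k\right\|+H_s\right)=o(T).
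\end{equation}

\subsubsection*{An auxiliary relation}
Let $\vt_k$ be $n_k$ of the coordinates $x_{k,i}$ which form a transcendence basis on $Y_k$. There is a nonzero polynomial $q_k\in\Omega_k[\vt_k]$ such that all $q_kx_{k,i}^{\pm1}$ are integral over $\Omega_k[\vt_k]$. Both $q_k$ and the corresponding monic equations have coefficients of height $o(H_k)$. Hence there are $B_{k,v}\ge1$ with $\sum_v\log B_{k,v}=o(H_k)$ such that
\[
\max_i\left\{|q_k|_v,\ |q_kx_{k,i}|_v,\ |q_kx_{k,i}^{-1}|_v\right\}\le B_{k,v}
\]
at all points of $Y_k$ for which $\vt_k$ lies in the closed $v$-adic unit polydisc.

Put $q=\prod_kq_k^{2\delta_k}$ and $B_v=\prod_kB_{k,v}^{2\delta_k}$. Call $\ve\in\Z^m$ \emph{admissible} if $|\ve_k|\le2\delta_k$ for all $k$. For such $\ve$, the function $q\vx^\ve$ is integral over $\Qb[\vt]$, and above the unit polydisc
\begin{equation}\label{eq:sup}
|q\vx^\ve|_v\le B_v,\qquad\text{where}\quad\sum_v\log B_v=o(T).
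\end{equation}

The $Y_k$ have bounded degree, so the admissible monomials span a space of dimension at most $c_1\Pi$ on $Y$, for some constant $c_1$. Fix a positive integer $J$ with $(J+1)\sharp\,\cP\ge2c_1\Pi$, and put
\[
w=x_{1,1}^{\lfloor\delta_1/J\rfloor}.
\]
We look for $P_j=\sum_{\ve\in\cP}p_{j,\ve}\vx^\ve$, not all zero, such that
\begin{equation}\label{eq:aux}
P_0+P_1w+\ldots+P_Jw^J=0\qquad\text{on }Y.
\end{equation}
All monomials in~\eqref{eq:aux} are admissible.

The points of $Y$ at which $q\ne0$ and all entries of $\vt$ are roots of unity are Zariski dense. So~\eqref{eq:aux} amounts to vanishing at some $c_1\Pi$ or fewer of these points. By~\eqref{eq:sup}, each of these linear conditions has height $o(T)$. Lemma~\ref{lem:siegel} gives a solution $\mathbf p=(p_{j,\ve})\ne0$ with
\begin{equation}\label{eq:hp}
\hp(\mathbf p)=o(T).
\end{equation}
By~\eqref{eq:indep}, some $P=P_j$ is not identically zero on $Y$.

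\subsubsection*{The index at $\vz$}
Since $\vz_k$ is generic on $Y_k$ over $\Omega_k$, the variety $Y$ is smooth at $\vz$, and $\vu_k=\vt_k-\vt_k(\vz)$ are local coordinates there. We claim that $P$ has index $o(1)$ at $\vz$.

Let $G$ be the norm of $qP$ from $\Qb(Y)$ to $\Qb(\vt)$. It is a nonzero polynomial. At a general point, it is the product of the values of $qP$ over the fibre, whose cardinality is bounded.

The functions $q_k$ and $q_kx_{k,i}^{\pm1}$ grow at most like a fixed power of $|\vt_k|$, so $G$ has degree $O(\delta_k)$ in $\vt_k$. At each place, the coefficients of $G$ are bounded by its supremum on the unit polydisc. So~\eqref{eq:sup} and~\eqref{eq:hp} give $\hp(G)=o(T)$. Moreover, $G/(qP)$ is integral over $\Qb[\vt]$, and hence regular at the smooth point $\vz$. Thus the index of $G$ at $\vt(\vz)$ is at least that of $P$ at $\vz$.

If the claim fails, we apply Lemma~\ref{lem:prod}, with all $\delta_k$ multiplied by a suitable constant. For some $k$, it shows that $\vt_k(\vz)$ is a zero of a nonzero polynomial of bounded degree and of height $o(T/\delta_k)=o(H_k)$. Passing to the ultralimit, the entries of $\vt_k(\vz)$ are algebraically dependent over $\Omega_k$. This contradicts the choice of $\vt_k$ and proves the claim.

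\subsubsection*{Comparing heights}
Let $\vu^{\bkap}$ be a monomial of least weight occurring in the Taylor expansions of $P_0,\ldots,P_J$ at $\vz$, and let $b_j$ be its coefficient in $P_j$. Then $\mathbf b=(b_0,\ldots,b_J)\ne0$ and $|\bkap_k|=o(\delta_k)$. By the minimality of the weight, \eqref{eq:aux} gives
\[
b_0+b_1w(\vz)+\ldots+b_Jw(\vz)^J=0.
\]
Hence, by~\eqref{eq:scales},
\begin{equation}\label{eq:lower}
\hp(\mathbf b)\ge h(w(\vz))-\log2\gg T.
\end{equation}

To bound $\hp(\mathbf b)$ from above, write $x_{k,i}=z_{k,i}(1+\varphi_{k,i}(\vu_k))$ with $\varphi_{k,i}(0)=0$. The minimal polynomial of $x_{k,i}$ over $\Omega_k(\vt_k)$ is separable and $\vz_k$ is generic. So $\varphi=\varphi_{k,i}$ satisfies a polynomial equation $Q(\vu_k,\varphi)=0$ of bounded degree and of height $O(H_k)$, with
\[
Q(0,0)=0\mand\frac{\partial Q}{\partial\varphi}(0,0)=1.
\]
Let $M_{k,v}\ge1$ be the largest $v$-adic absolute value of the coefficients of these equations in the $k$th block. Put $R_{k,v}=M_{k,v}^2$ for finite $v$, and $R_{k,v}=c_2M_{k,v}^2$, with a large constant $c_2$, for infinite $v$. Then $\sum_v\log R_{k,v}=O(H_k)$.

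By the implicit function theorem, $\varphi_{k,i}$ converges on the open polydisc of radius $1/R_{k,v}$. There it satisfies $|\varphi_{k,i}|_v<1$ for finite $v$, and $|\varphi_{k,i}|_v\le1/2$ for infinite $v$. Cauchy's inequalities now give
\[
|b_j|_v\le C_v\max_{\ve\in\cP}|p_{j,\ve}|_v\,\max_{\ve\in\cP}|\vz^\ve|_v\prod_{k=1}^sR_{k,v}^{|\bkap_k|},
\]
where $C_v=1$ for finite $v$ and $C_v=2^{\delta_1+\ldots+\delta_s}\sharp\,\cP$ for infinite $v$. Using~\eqref{eq:monom} and~\eqref{eq:hp}, we obtain
\[
\hp(\mathbf b)\le o(T)+O\left(\sum_{k=1}^s|\bkap_k|H_k\right)=o(T).
\]
This contradicts~\eqref{eq:lower}. Hence~\eqref{eq:high} holds, and Proposition~\ref{prop:ZP} follows.

\end{document}
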